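\documentclass[]{amsart}
\usepackage{amsmath, amsthm, amsfonts}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\OO}{{\mathcal O}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\begin{document}

\title{The coniveau of diagonal complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The primitive cohomology of a smooth complete intersection
$X\subset \PP^{m-1}$ of $r$ hypersurfaces of degree $d$ lies in the
step $F^c$ of the Hodge filtration, where $c=\lceil m/d\rceil-r$. The
generalized Hodge conjecture \cite{groth} predicts that it is
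supported in codimension $c$, and the Bloch-Beilinson conjectures
predict that $CH_i(X)_\Q=\Q$ for $0\le i<c$ \cite{paranjape}. Both
statements are open already for $c=2$ \cite{voisin2}. They are known
for intersections of quadrics \cite{otw} and for some special
hypersurfaces \cite{voisin1}. The results that apply to all equations
\cite{elv, otw} require $m$ to grow like $rd^c$ when $c$ is fixed.

In this paper we deal with the complete intersections defined by
diagonal equations, in any degree, dimension and codimension. We prove
both predictions for all of them, together with a sharp version for
each piece of the motive cut out by the diagonal automorphisms. The
sharp version yields the whole generalized Hodge conjecture for a very
general diagonal complete intersection, and for every abelian cover of
projective space branched along very general hyperplanes. We also
obtain the Hodge conjecture for all smooth intersections of two
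diagonal hypersurfaces of the same degree. These last results rely on
the recent proof of the Hodge conjecture for CM abelian varieties
\cite{openai}, which takes care of the case of one equation. Our
method needs the diagonal form, and it does not reach the general
complete intersection.

Varieties are defined over $\C$. Chow groups, Chow motives and
cohomology have rational coefficients unless otherwise stated. We
write $h(X)$ for the motive of $X$ and $\LL$ for the Lefschetz motive.
Let $N^cH^k(X)$ be the space of classes that vanish off a closed set
of codimension at least $c$. The generalized Hodge conjecture says
that it contains every rational sub Hodge structure lying in
$F^cH^k(X)$.

Fix $d\ge 2$ and an $r\times m$ matrix $A=(a_{ji})$ of rank $r\ge 1$,
with $n=m-r-1\ge 1$. From now on $X\subset\PP^{m-1}$ is given by
$$a_{j1}x_1^d+\cdots+a_{jm}x_m^d=0,\qquad j=1,\ldots,r.$$
The group $G=\mu_d^m/\mu_d$ acts on $X$. The substitution $y_i=x_i^d$
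identifies the quotient with $P=\PP(\ker A)\cong\PP^n$. By the
Jacobian criterion, $X$ is smooth exactly when any $n+1$ of the $y_i$
are independent on $\ker A$, or equivalently when all $r\times r$
minors of $A$ are nonzero. We assume this everywhere except in
theorem~\ref{thm:sing}.

A character of $G$ is a tuple $\chi=(\chi_i)\in(\Z/d)^m$ with sum
zero. Choose representatives $0\le\chi_i<d$, let $z(\chi)$ be the
number of zero entries, and put
$$|\chi|=\frac1d\sum_i\chi_i,\qquad
w(\chi)=z(\chi)+\min_{t\in(\Z/d)^*}|t\chi|,\qquad
c(\chi)=\max(0,\,w(\chi)-r).$$
These are integers, and $w(\chi)\ge\lceil m/d\rceil$. Let
$e_\chi\in\Q[G]$ be the sum of the idempotents of the distinct
characters $t\chi$. Since $-\chi$ is one of them, $e_\chi$ is equal to
its transpose as a correspondence. Set $h(X)_\chi=(X,e_\chi)$. The
trivial character gives $h(P)$, and the other pieces have cohomology
only in degree $n$. Our main results can be summarized as follows.

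\begin{thm}\label{thm:main}
Let $X$ be a smooth diagonal complete intersection, and let
$\chi\ne0$.
\begin{enumerate}
\item[(a)] If $e_\chi H^n(X)\ne 0$, then $c(\chi)$ is the largest $c$
for which it lies in $F^c$.
\item[(b)] $e_\chi H^n(X)\subseteq N^{c(\chi)}H^n(X)$, and
$e_\chi CH_i(X)=0$ for $i<c(\chi)$.
\item[(c)] If $A$ is very general, the generalized Hodge conjecture
holds for $X$.
\end{enumerate}
\end{thm}

The three parts are corollary~\ref{cor:hodge},
corollary~\ref{cor:coniveau} and theorem~\ref{thm:ghc}. Zero entries
of $\chi$ can usually be removed by the next lemma.

\begin{lemma}\label{lemma:reduce}
Let $\chi\ne 0$ and $z=z(\chi)$. If $z\ge r$ then $h(X)_\chi=0$.
Otherwise $h(X)_\chi\cong h(X')_{\chi'}$, where $X'$ is a smooth
intersection of $r-z$ diagonal hypersurfaces in $\PP^{m-z-1}$ and
$\chi'$ consists of the nonzero entries of $\chi$. The number $w-r$ is
the same for both.
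\end{lemma}

\begin{proof}
Forget $\min(z,r)$ of the coordinates with $\chi_i=0$. At least $n+1$
coordinates remain, so this defines a morphism from $X$ onto a smooth
diagonal complete intersection $X'$. It is the quotient by the
corresponding factors $\mu_d$, on which $\chi$ is trivial. When
$z\ge r$ we have $X'=\PP^n$, and $G$ acts trivially on its motive.
\end{proof}

\section{Hodge types and monodromy}

Let $H_\chi\subset H^n(X,\C)$ denote the $\chi$-eigenspace. The facts
in this section belong to the standard theory of hypergeometric
integrals. We include proofs in the form that we need.

\begin{prop}\label{prop:hodge}
Suppose that $\chi$ has no zero entries. The least $p$ with
$H_\chi^{p,n-p}\ne0$ is $p_0=\max(0,n+1-|\chi|)$. If $p_0>0$, this
space has dimension $\binom{r+p_0-1}{p_0}$.
\end{prop}

\begin{proof}
Let $\pi:X\to P$ be the quotient map and let $D\subset P$ be the
union of the hyperplanes $y_i=0$. Put $b=|\chi|\ge1$. A computation
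in local coordinates shows that multiplication by $\prod x_i^{\chi_i}$
identifies $\Omega_P^p(\log D)(-b)$ with the $\chi$-eigensheaf of
$\pi_*\Omega_X^p$.

The sheaf of one forms on $\PP^{m-1}$ with logarithmic poles along
the coordinate hyperplanes is trivial, and $P$ is transverse to all
their intersections. So the conormal sequence takes the form (cf.\
\cite{dk})
$$0\to\OO_P(-1)^r\to\OO_P^{m-1}\to\Omega_P^1(\log D)\to0.$$
Hence $\Omega_P^p(\log D)(-b)$ has a left resolution with $j$th term
$$S^j\C^r\otimes\wedge^{p-j}\C^{m-1}\otimes\OO_P(-j-b),
\qquad 0\le j\le p.$$
This term is acyclic when $j+b\le n$. So there is no cohomology for
$p<p_0$. If $p=p_0>0$, only the term $j=p_0$ contributes, and it gives
$S^{p_0}\C^r$ in degree $n-p_0$. If $p_0=0$ then $b\ge n+1$ and
$H^n(\OO_P(-b))\ne0$.
\end{proof}

\begin{cor}\label{cor:hodge}
Let $\chi\ne0$. Then $e_\chi H^n(X)\neq0$ if and only if $z(\chi)<r$.
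In that case it lies in $F^{c(\chi)}$ but not in $F^{c(\chi)+1}$.
\end{cor}

\begin{proof}
By lemma~\ref{lemma:reduce}, we can assume that $z(\chi)=0$. Then
$|\chi|+|-\chi|=m$, so $n+1-|\chi|=|-\chi|-r$. Now take the minimum of
$p_0$ over the characters $t\chi$.
\end{proof}

The smooth varieties $X$ form a family over a Zariski open subset $T$
of the Grassmannian of $(n+1)$-dimensional subspaces of $\C^m$. The
next result is a case of the irreducibility of nonresonant
hypergeometric systems \cite{gkz}.

\begin{prop}\label{prop:irred}
For $\chi\ne0$, the representation of $\pi_1(T)$ on $H_\chi$ is
irreducible or zero.
\end{prop}

\begin{proof}
We may assume that $\chi_m\ne0$. Regard the $y_i$ as linear forms on
$\C^{n+1}$. It is enough to prove irreducibility for the subfamily in
which $y_1,\ldots,y_{m-1}$ are fixed and $\xi=y_m$ varies in a Zariski
open subset of the dual space.

Consider the cover of $\C^{n+1}$ given by $x_i^d=y_i$ for $i<m$. Its
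group is $\mu_d^{m-1}\cong G$. The $\chi$-eigensheaf of the direct
image of $\C$ is $K=j_!L$. Here $j:U\to\C^{n+1}$ is the complement of
the hyperplanes $y_i=0$ with $i<m$ and $\chi_i\ne0$, and $L$ is a rank
one local system with nontrivial monodromy around each of them. The
last factor $\mu_d$ fixes $\{x_m=0\}$ pointwise, so
\begin{equation}\label{eq:affine}
H_\chi=H^n_c(X-\{x_m=0\},\C)_\chi=H^n_c(\{\xi=1\},K).
\end{equation}

Since $\chi_m\ne0$, the monodromy of $L$ along the orbits of $\C^*$ is
nontrivial. Therefore $H^*(U,L)=0$ and $H_c^*(\{\xi=0\},K)=0$. The
first vanishing shows that $j_!L\to Rj_*L$ is an isomorphism at the
origin. It is also an isomorphism elsewhere, because the hyperplanes
cross normally there. So $K[n+1]$ is a simple monodromic perverse
sheaf.

The Fourier-Sato transform is an equivalence between the categories of
monodromic perverse sheaves on a vector space and on its dual
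\cite{brylinski}. Up to a shift, it takes $K$ to the complex with
stalks $R\Gamma_c(\{\mathrm{Re}\,\xi\ge0\},K)$. The subset $\xi=0$
contributes nothing. Scaling identifies the rest with
$\{\xi=1\}\times\Sigma$, where
$\Sigma=\{t\in\C^*\mid \mathrm{Re}\,t\ge0\}$, and $K$ is pulled back
from the first factor. These identifications hold in families over
$\xi$, and $R\Gamma_c(\Sigma,\C)=\C[-1]$. Thus the local system
\eqref{eq:affine} is, up to a shift, the restriction of a simple
perverse sheaf to a dense Zariski open set. It is therefore
irreducible or zero.
\end{proof}

\section{Estimates for Fermat hypersurfaces}

We will use the following result, which is at present available as a
preprint. See \cite{expos} for an account of it.

\begin{thm}[OpenAI \cite{openai}]\label{thm:cm}
Every rational Hodge class on a complex abelian variety with complex
multiplication is a rational linear combination of classes of
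algebraic cycles.
\end{thm}

Hazama \cite{hazama} and Abdulali \cite{abdulali} showed that this
statement implies the generalized Hodge conjecture for CM abelian
varieties. Their argument lifts to Chow groups by Kimura's nilpotence
theorem, as Barbieri-Viale \cite{bv} has done for zero cycles on
quotients of CM abelian varieties. We need the following form of it.

\begin{prop}\label{prop:fermat}
Let $F\subset\PP^{s-1}$ be the Fermat hypersurface of degree $d$, with
$s\ge3$, and let $\chi$ be a character of $\mu_d^s/\mu_d$ with no zero
entries. Then $h(F)_\chi$ is a direct summand of
$h(B)\otimes\LL^{w(\chi)-1}$, where $B$ is a CM abelian variety or a
finite set.
\end{prop}

\begin{proof}
Put $w=w(\chi)$ and $V=e_\chi H^{s-2}(F)$. Each $H_{t\chi}$ is a line
of type $(s-1-|t\chi|,|t\chi|-1)$ \cite{shioda}. So $V$ has dimension
one over the cyclotomic field $E=e_\chi\Q[G]$. The twist $V(w-1)$ has
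weight $k=s-2w$. Its component at an embedding $\sigma$ of $E$ has
type $(p(\sigma),p(\bar\sigma))$, where $p(\sigma)\ge0$ and
$p(\sigma)+p(\bar\sigma)=k$.

If $k=0$, then $V(w-1)\cong H^0(B)$ for a finite set $B$. Otherwise
$E$ is a CM field. Choose one $\sigma$ from each conjugate pair, and
define CM types $\Phi_1,\ldots,\Phi_k$ by putting $\sigma$ in $\Phi_j$
if $j\le p(\sigma)$ and $\bar\sigma$ in $\Phi_j$ if not. Let $B_j$ be
an abelian variety of CM type $(E,\Phi_j)$, and let $B=\prod B_j$.
Then
$$V(w-1)\cong H^1(B_1)\otimes_E\cdots\otimes_EH^1(B_k),$$
since both sides are lines over $E$ with the same Hodge types. So
$V(w-1)$ is a direct summand of $H^k(B)$ in either case.

By the inductive construction of Shioda and Katsura \cite{sk}, $h(F)$
is a summand of a sum of Tate twists of motives of powers of the
Fermat curve. The Jacobian of this curve has complex multiplication.
So theorem~\ref{thm:cm} gives the Hodge conjecture for $F\times B$.
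We obtain morphisms
$$h(F)_\chi\to h(B)\otimes\LL^{w-1}\to h(F)_\chi$$
whose composite acts as the identity on cohomology. The same
description shows that $h(F)$ is finite dimensional in the sense of
Kimura, so its homologically trivial endomorphisms are nilpotent
\cite[prop.~7.5]{kimura}. Hence the composite is an automorphism.
\end{proof}

\begin{remark}\label{rmk:elem}
If $w(\chi)$ is replaced by $\lceil s/d\rceil$ and $B$ by some smooth
projective variety, theorem~\ref{thm:cm} is not needed. Any $d$
elements of $\Z/d$ contain a nonempty subfamily with sum zero, so
$\chi$ splits into $l\ge\lceil s/d\rceil$ blocks with sum zero. The
join correspondence from the product of the $l$ smaller Fermat
hypersurfaces raises degrees by $2(l-1)$, and its image contains $V$
\cite{shioda}. Composed with its transpose, it is a nonzero scalar on
$V$, and we conclude by nilpotence as before.
\end{remark}

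\section{Estimates for linear systems}

Let $\Lambda\cong\PP^{r-1}$ be the projectivized row space of $A$. Its
points $\lambda=[\lambda_1,\ldots,\lambda_m]$ parameterize the
diagonal hypersurfaces through $X$. Their total space is
$$W=\Big\{(\lambda,x)\in\Lambda\times\PP^{m-1}\ \Big|\
\sum\lambda_ix_i^d=0\Big\},$$
and $G$ acts on it through $x$. We pass from $X$ to $W$ by the Cayley
trick, and then study the fibration $W\to\Lambda$ stratum by stratum.
The fibres are Fermat hypersurfaces or cones over them. We will use
repeatedly that a subgroup of $G$ acts trivially on the Chow groups of
a variety when its action extends to an action of a torus.

Let $F\subset\PP^{m-1}$ be the Fermat hypersurface, and let
$$Y=\{u\in\PP^{m-1}\mid [u_1^d,\ldots,u_m^d]\in\Lambda\}.$$
Since the minors of $A$ are nonzero, $Y$ is smooth of dimension $r-1$.
In cohomology, correspondences of the following kind go back to
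Terasoma \cite{terasoma}.

\begin{prop}\label{prop:dual}
If $\chi$ has no zero entries, then $h(X)_\chi\otimes\LL^{r-1}$ is a
direct summand of $h(Y)\otimes h(F)_\chi$.
\end{prop}

\begin{proof}
Write $e=e_\chi$. Since $X$ is smooth, so is $W$. Let
$\iota:\Lambda\times X\to W$ be the inclusion, which has codimension
$r-1$, and let $p:\Lambda\times X\to X$ be the projection. The normal
bundle of $\iota$ is the kernel of $\OO(0,d)^r\to\OO(1,d)$. Its
restriction to a fibre of $p$ is $\Omega_\Lambda^1(1)$, whose top
Chern class has degree $(-1)^{r-1}$. So the self intersection formula
gives
$$p_*\iota^*\iota_*p^*=(-1)^{r-1}\Delta_X$$
as correspondences. All of these maps commute with $G$. Therefore
$h(X)_\chi\otimes\LL^{r-1}$ is a summand of $(W,e)$.

Let $W^o$ and $Y^o$ be the preimages of the open subset of $\Lambda$
on which no $\lambda_i$ vanishes. On $W_i=W\cap\{\lambda_i=0\}$ the
equation does not involve $x_i$, so the action of the $i$th factor
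$\mu_d$ extends to $\C^*$. As $\chi_i\ne0$, it follows that
$eCH_*(S\times W_i)=0$ for every variety $S$. The localization
sequence now shows that restriction is an isomorphism
\begin{equation}\label{eq:open}
eCH_*(S\times W)\cong eCH_*(S\times W^o).
\end{equation}

The map
$$\rho:Y^o\times F\to W^o,\qquad (u,v)\mapsto([u_i^d],[v_i/u_i])$$
is finite and \'etale of degree $|G|$. It is equivariant when $G$ acts
on the left side through $F$. Let $\Gamma$ be the closure of its graph
in $(Y\times F)\times W$. This lies in the fibre product over
$\Lambda$, so its part over $W^o$ is just the graph. Thus for $S$
smooth and projective, and $\xi\in CH_*(S\times Y\times F)$, we have
$$(\Gamma_*\xi)|_{S\times W^o}=\rho_*(\xi|_{S\times Y^o\times F}).$$

Given $\eta\in eCH_*(S\times W)$, choose $\xi$ extending
$|G|^{-1}\rho^*\eta$. Then $e\Gamma_*e\xi$ and $\eta$ agree on
$S\times W^o$, so they are equal by \eqref{eq:open}. Apply this with
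$S=W$ and $\eta=e$. We get an identity of correspondences
$$e=e\circ\Gamma\circ e\circ\xi.$$
Both $\Gamma$ and $\xi$ have degree zero, because
$\dim W=\dim (Y\times F)$. Hence $(W,e)$ is a summand of
$h(Y)\otimes h(F)_\chi$.
\end{proof}

\begin{thm}\label{thm:motive}
For every $\chi\ne0$, the motive $h(X)_\chi$ is a direct summand of
$$h(Y'\times B)\otimes\LL^{w(\chi)-r},$$
where $Y'$ is smooth and projective of dimension at most $r-1$, and
$B$ is a CM abelian variety or a finite set.
\end{thm}

\begin{proof}
By lemma~\ref{lemma:reduce}, we can assume that $\chi$ has no zero
entries. Now combine propositions \ref{prop:dual} and
\ref{prop:fermat}.
\end{proof}

Finite dimensionality has been used only for the Fermat hypersurface.
We do not need to know it for $X$ or $Y$.

\begin{cor}\label{cor:coniveau}
For $\chi\ne0$, we have $e_\chi H^n(X)\subseteq N^{c(\chi)}H^n(X)$,
and $e_\chi CH_i(X)=0$ for $i<c(\chi)$.
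\end{cor}

\begin{proof}
We can assume that $c=c(\chi)>0$. Put $Z=Y'\times B$. Then
$e_\chi CH_i(X)$ is a summand of $CH_{i-c}(Z)$, which is zero for
$i<c$. Also $e_\chi H^n(X)$ is the image of $H^{n-2c}(Z)$ under a
cycle of dimension $n-c$ on $Z\times X$. This image vanishes off the
projection of the support of the cycle to $X$.
\end{proof}

Arapura \cite{arapura} defines the motivic dimension $\mu(X)$ as the
least integer such that $H^k(X)$ is supported in codimension at least
$(k-\mu(X))/2$ for all $k$. He observes that it is bounded below by
the Hodge level, and that the generalized Hodge conjecture would force
equality.

\begin{cor}
Every smooth diagonal complete intersection satisfies
$$\mu(X)=\max\{|p-q|\mid h^{pq}(X)\ne0\}.$$
\end{cor}

\begin{proof}
The invariant cohomology is algebraic. Every other nonzero piece has
level $n-2c(\chi)$ by corollary~\ref{cor:hodge}, and it is supported
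in codimension $c(\chi)$ by corollary~\ref{cor:coniveau}.
\end{proof}

The estimate for Chow groups does not require smoothness. In this
form it is the analogue for cycles of the Ax-Katz theorem for diagonal
equations.

\begin{thm}\label{thm:sing}
Let $A$ be any matrix of rank $r$. Then $e_\chi CH_i(X)=0$ for
$\chi\neq0$ and $i<w(\chi)-r$. In particular $CH_i(X)=\Q$ for
$0\le i<\lceil m/d\rceil-r$.
\end{thm}

\begin{proof}
Write $e=e_\chi$. Let $U=\PP^{m-1}-X$ and
$U'=(\Lambda\times\PP^{m-1})-W$. The projection $U'\to U$ is an affine
bundle of rank $r-1$. We use Bloch's higher Chow groups \cite{bloch},
indexed by dimension. By the projective bundle formula, $e$ kills
those of $\PP^{m-1}$ and of $\Lambda\times\PP^{m-1}$. So localization
and homotopy invariance give
$$eCH_i(X)\cong eCH_i(U,1)\cong eCH_{i+r-1}(U',1)\cong
eCH_{i+r-1}(W).$$

Partition $\Lambda$ into the smooth locally closed sets $\Lambda_I$,
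where $I$ is the set of indices with $\lambda_i\ne0$. By localization,
it suffices to show that $eCH_k(W|_{\Lambda_I})=0$ for all $I$ and all
$k<w(\chi)-1$. If $\chi_i\ne0$ for some $i\notin I$, this holds
because the action of the $i$th factor extends to $\C^*$. So assume
that $I$ contains the support of $\chi$.

Extracting $d$th roots of the ratios of the $\lambda_i$, $i\in I$,
gives a finite \'etale cover $S\to\Lambda_I$. Over $S$, the family is
equivariantly the product of $S$ with the cone over the Fermat
hypersurface $F_I\subset\PP^{|I|-1}$. The vertex of the cone is a
linear space and contributes nothing. Its complement is a vector
bundle of rank $m-|I|$ over $F_I$. So it is enough to prove that
$$eCH_{k-m+|I|}(S\times F_I)=0.$$
If $\chi_i=0$ for some $i\in I$, this holds because the quotient of
$F_I$ by the $i$th factor is a projective space. Otherwise
$m-|I|=z(\chi)$, and $k-m+|I|<w(\chi|_I)-1$. The group then vanishes
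by proposition~\ref{prop:fermat} if $|I|\ge3$, and because the index
is negative if $|I|=2$.

For the last statement, note that $CH_i(X)^G=CH_i(P)$ and that
$w(\chi)\ge\lceil m/d\rceil$.
\end{proof}

By remark~\ref{rmk:elem}, the last statement is independent of
theorem~\ref{thm:cm}.

\begin{ex}
A smooth intersection of two diagonal quintics in $\PP^N$ has
$CH_1(X)=\Q$ as soon as $N\ge15$, and its primitive cohomology is then
supported in codimension two. This is the range predicted by Hodge
theory. The bound of \cite{elv} requires $N\ge30$.
\end{ex}

\section{Consequences for the Hodge conjectures}

Here ``very general'' means outside a countable union of images of
proper analytic subsets of the universal cover $\tilde T$ of $T$.

\begin{thm}\label{thm:ghc}
The generalized Hodge conjecture holds for a very general diagonal
complete intersection of any degree, dimension and codimension.
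\end{thm}

\begin{proof}
Outside degree $n$, the cohomology is spanned by powers of the
hyperplane class. So we need only consider $H^n(X)$, which we
trivialize over $\tilde T$. For an integer $c$ and a rational
endomorphism $\phi$ of $H^n(X)$, consider the points of $\tilde T$ at
which $\phi$ preserves the Hodge filtration and has image in $F^c$.
They form a closed analytic subset. There are countably many such
subsets, and we discard the images of those that are proper.

Let $X$ correspond to one of the remaining points. Let $V\subseteq
H^n(X)$ be the largest rational sub Hodge structure contained in
$F^c$. It is stable under $G$. By semisimplicity, it is the image of
an endomorphism $\phi$ of Hodge structures. By our choice of $X$, the
conditions on $\phi$ hold on all of $\tilde T$. Thus every monodromy
translate of $V$ is again a sub Hodge structure contained in $F^c$.
So $V$ is stable under $\pi_1(T)$.

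By proposition~\ref{prop:irred}, $V_\C$ contains each $H_\chi$,
$\chi\ne0$, that it meets nontrivially. Since $V$ is rational, it is
the sum of $V^G$ and of some of the spaces $e_\chi H^n(X)$. Each
nonzero space that occurs has $c(\chi)\ge c$ by
corollary~\ref{cor:hodge}, so it lies in $N^c$ by
corollary~\ref{cor:coniveau}. If $V^G\ne0$, then it is spanned by the
class of a linear section of codimension $n/2$, and $n/2\ge c$.
Therefore $V\subseteq N^cH^n(X)$.
\end{proof}

An abelian cover of $\PP^n$ branched along hyperplanes in general
position has quotient singularities. Its cohomology is pure, and the
conjectures can be stated for it without change.

\begin{cor}
Let $Z\to\PP^n$ be a normal connected abelian cover branched along
hyperplanes in general position. Let $H^n(Z)_0$ be the kernel of the
trace to $H^n(\PP^n)$.
\begin{enumerate}
\item[(a)] If $H^n(Z)_0$ lies in $F^c$, with $c\le n$, then it is
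supported in codimension $c$, and $CH_i(Z)=\Q$ for $0\le i<c$.
\item[(b)] If the hyperplanes are very general, the generalized Hodge
conjecture holds for $Z$.
\end{enumerate}
\end{cor}

\begin{proof}
After adding very general hyperplanes, we can assume that there are
$m\ge n+2$ of them. The first homology of their complement is
$\Z^m/\Z$. So $Z=X/H$ for a suitable $d$ and a subgroup $H\subset G$.
The cohomology and the Chow groups of $Z$ are the $H$-invariants of
those of $X$, and $X\to Z$ preserves the codimension of closed sets.
Part (a) follows from lemma~\ref{lemma:reduce} and corollaries
\ref{cor:hodge} and \ref{cor:coniveau}, applied to the characters
trivial on $H$. Part (b) follows from the theorem.
\end{proof}

These statements have content even when $X$ is of general type, so
that the bound $\lceil m/d\rceil-r$ says nothing.

\begin{ex}
Let $X\subset\PP^5$ be any smooth intersection of two diagonal
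hypersurfaces of degree $33$, and let $\chi=(1,4,16,22,25,31)$. A
conjugate of this character appears in da Silva's study of the Fermat
fourfold \cite{dasilva}. Multiplication by $4$ permutes the entries,
and $\pm1,\pm10$ represent the cosets of $\langle4\rangle$ in
$(\Z/33)^*$. Since $|\chi|=|10\chi|=3$, we have $|t\chi|=3$ for all
$20$ units $t$. By proposition~\ref{prop:hodge}, $e_\chi H^3(X)$ has
Hodge numbers $(0,40,40,0)$. By corollary~\ref{cor:coniveau} it is
supported on a surface. So the corresponding $40$-dimensional abelian
subvariety of the intermediate Jacobian consists of Abel-Jacobi images
of algebraic cycles.
\end{ex}

For two equations, the ordinary Hodge conjecture needs no assumption
on the coefficients.

\begin{thm}
The Hodge conjecture holds for every smooth complete intersection of
two diagonal hypersurfaces of the same degree.
\end{thm}

\begin{proof}
By theorem~\ref{thm:motive}, it is enough to prove it for $Y'\times
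B$, where $\dim Y'\le1$ and $B$ is a CM abelian variety or a point. In
view of theorem~\ref{thm:cm}, the only case to consider is a Hodge
class $\alpha\in H^1(Y')\otimes H^{2p-1}(B)$, with $Y'$ a connected
curve. View $\alpha$ as a morphism of Hodge structures
$H^{2p-1}(B)^*(-p)\to H^1(Y')$. Its image has weight one and
commutative Mumford-Tate group. So the image is $f^*H^1(B')$, where
$B'$ is a CM quotient of the Jacobian of $Y'$ and $f:Y'\to B'$ is the
induced map. Therefore $\alpha$ is the pullback of a Hodge class on
$B'\times B$, which is algebraic by theorem~\ref{thm:cm}.
\end{proof}

\end{document}
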